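\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\I{\mathcal{I}}
\def\L{\mathcal{L}}
\def\W{\mathbb{W}}
\def\eps{\varepsilon}
\def\kap{\varkappa}
\def\supp{\operatorname{supp}}
\def\Lip{\operatorname{Lip}}
\def\capa{\operatorname{cap}}
\def\one{\mathbf{1}}

\begin{document}

\title[Nonlocal equations and the Wolff energy]{The Painlev\'e problem for nonlinear nonlocal equations and the Wolff energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d\geq 2$ and $\alpha\in(1,2)$. We determine the removable sets for Lipschitz solutions of quasilinear nonlocal elliptic equations of order $\alpha$, including the equation of nonlocal minimal graphs. These sets do not depend on the equation: they are the null sets of a Wolff capacity.

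As an application, the Wolff energy characterizes $L^2(\mu)$ boundedness for the gradient of the fundamental solution of every symmetric stable operator with smooth positive angular density. For the fractional Laplacian both results are due to Jaye, Nazarov, Reguera and Tolsa. The proof given here is short, and rests on an obstacle problem.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq 2$ and $\alpha\in(1,2)$, and put $s=d+1-\alpha$, so that $d-1<s<d$. We study the operators
\begin{equation}\label{op}
\I u(x)=\text{p.v.}\int_{\R^d}\Phi\Bigl(\frac{z}{|z|},\frac{u(x+z)-u(x)}{|z|}\Bigr)\frac{dz}{|z|^{d+\alpha-1}},
\end{equation}
where $\Phi\in C^\infty(\mathbb{S}^{d-1}\times\R)$ satisfies
\begin{equation}\label{hyp}
\Phi(-e,-p)=-\Phi(e,p),\qquad \Phi':=\partial_p\Phi>0,\qquad |\Phi(e,p)|\leq C|p|.
\end{equation}
The choice $\Phi=p$ gives the fractional Laplacian, and $\Phi=b(e)p$, with $b$ even and positive, gives the generator of a symmetric stable process. For $\Phi=\int_0^p(1+t^2)^{-(d+\alpha)/2}dt$, the equation $\I u=0$ says that the graph of $u$ is a nonlocal minimal surface of order $\alpha-1$ in the sense of \cite{CRS}.

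Let $E$ be a compact set. Consider the functions $u$ that are Lipschitz in some open set $U\supset E$, have $\int|u(x)|(1+|x|)^{-d-\alpha}dx<\infty$, and solve $\I u=0$ weakly in $U\setminus E$. We call $E$ \emph{removable for $\I$} if each such function solves $\I u=0$ in $U$. The Wolff potential and capacity are
$$W_\mu(x)=\int_0^\infty\Bigl(\frac{\mu(B(x,r))}{r^s}\Bigr)^2\frac{dr}{r},$$
$$\capa_s(E)=\sup\bigl\{\mu(E):\supp(\mu)\subset E,\ W_\mu\leq 1\text{ in }\R^d\bigr\}.$$
This is comparable to the Riesz capacity $\dot C_{\frac23(d-s),\frac32}$ of \cite{AH}.

\begin{thm}\label{main}
Suppose that $\Phi$ satisfies \eqref{hyp}. A compact set $E\subset\R^d$ is removable for $\I$ if and only if $\capa_s(E)=0$.
\end{thm}

The theorem has the following quantitative form.

\begin{thm}\label{quant}
For each $L>0$ there is $C=C(d,\alpha,\Phi,L)$ with the following properties.

\emph{(i)} Let $u$ be $L$-Lipschitz in $\R^d$ and tend to zero at infinity. If $-\I u=\mu$ is a finite non-negative measure, then
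$$\int W_\mu\,d\mu\leq C\mu(\R^d).$$
In particular, $\mu(E)\leq C\capa_s(E)$ if $\mu$ is supported on a compact set $E$.

\emph{(ii)} For each compact set $E$ there is such a function $u$ for which $\mu$ is supported on $E$ and $\capa_s(E)\leq C\mu(E)$.
\end{thm}

For linear equations we obtain a statement about singular integrals.

\begin{cor}\label{sio}
Let $\Phi=b(e)p$, with $b$ smooth, even and positive. Let $K$ be the gradient of the homogeneous fundamental solution of $-\I$, and let $\mu$ be a locally finite non-atomic measure. The truncated singular integrals with kernel $K$ are uniformly bounded in $L^2(\mu)$ if and only if there is $C$ such that $\int_QW_{\mu|_Q}\,d\mu\leq C\mu(Q)$ for every cube $Q$.
\end{cor}

When $b$ is constant, $K$ is a multiple of the $s$-Riesz kernel $x/|x|^{s+1}$. The link between this kernel and the Wolff energy was found by Mateu--Prat--Verdera \cite{MPV} for $s<1$. For $s\in(d-1,d)$, Eiderman--Nazarov--Volberg \cite{ENV} proved that sets of finite $s$-dimensional Hausdorff measure are removable, and Reguera--Tolsa \cite{RT} treated uniformly disconnected sets. Jaye--Nazarov--Reguera--Tolsa \cite{JNRT} then proved Corollary \ref{sio} for the Riesz kernel. Combining this with Prat's theorem \cite{Pra}, they obtained Theorem \ref{main} for $\Phi=p$. The corresponding problem for the Laplacian has a different answer, due to D\k{a}browski--Tolsa \cite{DT}.

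The argument in \cite{JNRT} uses two blow-ups, a suppressed $T(1)$-theorem and a variational construction, and its authors suspect that it leans too heavily on the fractional Laplacian. Our results show that, in this range of $s$, neither rotation invariance nor linearity is needed. For nonlinear nonlocal equations we know only of sufficient conditions for removability, stated in terms of Sobolev capacities; see Kim--Lee \cite{KL} and Kim \cite{Kim}. The latter paper treats minimal graphs with no assumption on $u$ near $E$, for sets of zero $W^{\alpha-1,1}$-capacity. In the Lipschitz class, Theorem \ref{main} gives the exact condition, and so includes every compact set of $\sigma$-finite $s$-dimensional measure \cite[Chapter 5]{AH}.

The main idea is to lower the obstacle in an obstacle problem. This splits the measure into layers, each of which is an equilibrium measure, and a Wolff potential is easy to integrate against such a layer. Decompositions of this kind go back to Buyarov--Rakhmanov \cite{BR} in logarithmic potential theory. We also use two classical features of obstacle problems: the Lewy--Stampacchia inequality \cite{LS}, and the preservation of Lipschitz constants (see \cite{Sil}). Subharmonicity of a convex function of the gradient is likewise the starting point of \cite{ENV}. The converse direction uses cubic commutator estimates in the spirit of Constantin--E--Titi \cite{CET}.

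Two limitations should be stated. We use the comparison principle throughout, so we do not settle the conjecture, left open in \cite{JNRT}, concerning the Riesz transform with non-integer $s\in(1,d-1)$. Also, the condition $\Phi'>0$ with $\Phi$ smooth excludes the fractional $p$-Laplacian for $p\neq2$.

\part*{Part 0: Preliminaries}

\section{Notation}

Outside the appendix, measures are finite and non-negative, and we identify a non-negative integrable function with the measure it defines. Constants $C,c>0$ may depend on $d$, $\alpha$, $\Phi$ and the Lipschitz bound $L$ in force. We write $\Lip_0(U)$ for the Lipschitz functions with compact support in $U$, and
$$\hat z=\frac z{|z|},\qquad \delta_zu(x)=u(x+z)-u(x),\qquad D_zu=\frac{\delta_zu}{|z|}.$$
Fix a smooth radial $\chi\geq0$ with integral one and support in $B(0,1)$, and set $\chi_\rho=\rho^{-d}\chi(\cdot/\rho)$.

For $R\in(0,\infty]$, let $W^R_\mu$ be the Wolff potential with the integration restricted to $r<R$, and set
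$$\W_R(\mu)=\int_0^R\int_{\R^d}\frac{\mu(B(x,r))^3}{r^{2s+d}}\,dx\,\frac{dr}r,\qquad \W=\W_\infty .$$
Fubini's theorem and the inequality $a^3-b^3\leq3a^2(a-b)$ give, for $\nu\leq\mu$,
\begin{equation}\label{incr}
\int W^{R/2}_\mu d\mu\leq C\,\W_R(\mu),\qquad \W_R(\mu)-\W_R(\nu)\leq C\int W_\mu^{2R}\,d(\mu-\nu).
\end{equation}
In particular $\W(\mu)$ is comparable to $\int W_\mu d\mu$. The functional $\W_R^{1/3}$ is subadditive and weakly lower semicontinuous, and does not increase under mollification.

\begin{lem}\label{caplem}
Let $E$ be compact. If $\capa_s(E)=0$ and $\W_R(\mu)<\infty$ for some $R$, then $\mu(E)=0$. If $\supp(\mu)\subset E$ and $\W(\mu)\leq A\mu(E)$, then $\mu(E)\leq C\sqrt A\,\capa_s(E)$.
\end{lem}

\begin{proof}
The set $F=\{x\in E:W^{R/2}_\mu(x)\leq T\}$ is compact. If $x'$ is a point of $F$ nearest to $x$, then $\mu(F\cap B(x,r))\leq\mu(B(x',2r))$ for all $r$. Hence $W_{\mu|_F}\leq 4^sT+C\mu(F)^2R^{-2s}$ everywhere. Both claims now follow from \eqref{incr} and Chebyshev's inequality.
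\end{proof}

\section{A primer on weak solutions}

For $\phi\in\Lip_0(U)$, the weak form of \eqref{op} is
\begin{equation}\label{weak}
\langle-\I u,\phi\rangle=\frac12\iint\Phi(\hat z,D_zu(x))\,\delta_z\phi(x)\,\frac{dx\,dz}{|z|^{d+\alpha-1}}.
\end{equation}
Since $1<\alpha<2$, the integral converges absolutely for the functions considered in the introduction. If $u$ is globally Lipschitz, then $\phi$ may also be a Schwartz function. By dominated convergence, $\I u_n\to\I u$ as distributions whenever $L$-Lipschitz functions $u_n$ converge locally uniformly to $u$.

On $L$-Lipschitz functions, $\I$ is unchanged if $\Phi$ is replaced by the function $\Phi_L$ defined by
$$\Phi_L(e,0)=0,\qquad\Phi_L'(e,p)=\Phi'\bigl(e,\max(-L,\min(p,L))\bigr).$$
The derivative $\Phi_L'$ is Lipschitz in $p$, lies between two positive constants, and is invariant under $(e,p)\mapsto(-e,-p)$.

The next two lemmas concern globally Lipschitz functions $u,v$, and hold equally for $\Phi_L$. In both we use that
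$$A(x,z)=\Phi(\hat z,D_zv(x))-\Phi(\hat z,D_zu(x))$$
is bounded and has the sign of $\delta_z(v-u)(x)$.

\begin{lem}\label{comparison}
If $\limsup_{|x|\to\infty}(v-u)\leq0$, and $-\I v\leq-\I u$ in the open set $\{v>u\}$, then $v\leq u$.
\end{lem}

\begin{proof}
Test with $\phi=(v-u-c)_+$, where $c>0$. Since $A\,\delta_z\phi>0$ wherever $\delta_z\phi\neq0$, we get $\phi\equiv0$.
\end{proof}

\begin{lem}\label{contact}
Let $v\geq u$ and $F=\{v=u\}$. Suppose that $-\I v=\mu-g$, where $\mu$ is a measure and $g$ is continuous and vanishes on $F$. If $-\I u\leq\sigma$ in an open set $V$, where $\sigma$ is a measure, then $\mu|_F\leq\sigma$ in $V$.
\end{lem}

\begin{proof}
Take $0\leq\phi\in\Lip_0(V)$ and $\zeta_n=(1-n(v-u))_+$. Then
$$\int\phi\zeta_n\,d\mu-\int\phi\zeta_ng\,dx-\int\phi\,d\sigma\leq\frac12\iint A\,\delta_z(\phi\zeta_n)\frac{dx\,dz}{|z|^{d+\alpha-1}}.$$
As $A\,\delta_z\zeta_n\leq0$, we have the integrable upper bound $A\,\delta_z(\phi\zeta_n)\leq|A||\delta_z\phi|$. The pointwise limit is $A\,\delta_z(\phi\one_F)$. It vanishes if both or neither of $x,x+z$ lie in $F$, and is non-positive otherwise. Apply Fatou's lemma.
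\end{proof}

\section{A revised statement}

Part I is devoted to the following result. It says that a Lipschitz obstacle always produces a measure of finite Wolff energy.

\begin{prop}\label{key}
Let $\psi\in\Lip_0(\R^d)$ be $L$-Lipschitz, and let $M>0$. There exist an $L$-Lipschitz function $v$ tending to zero at infinity, and a measure $\mu$ supported in $\{v=\psi\}$, such that
$$0\leq v-\psi\leq CM^{-1/\alpha},\qquad -\I v=\mu-M(v-\psi),$$
and, for every finite $R$,
\begin{equation}\label{keyest}
\W_R(\mu)\leq C\bigl(1+M^2\|\psi\|_\infty^2R^{2(d-s)}\bigr)\mu(\R^d)+CM\|\psi\|_\infty\|\nabla\psi\|_2^2 .
\end{equation}
\end{prop}

\begin{proof}[Proof of the `if' direction of Theorem \ref{main}]
Let $\capa_s(E)=0$, and let $u$ and $U$ be as in the definition of removability. Choose open sets $E\subset V\Subset V'\Subset U$, and $\psi\in\Lip_0(\R^d)$ equal to $u$ on $V'$. For test functions supported in $V$, the integrands \eqref{weak} for $u$ and $\psi$ differ only when one of $x,x+z$ lies outside $V'$. Hence $\I\psi-\I u$ is a bounded function in $V$. In particular $-\I\psi\leq C_0$ in $V\setminus E$ for some $C_0>0$.

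Apply Proposition \ref{key}. Lemma \ref{contact} gives $\mu\leq C_0\,dx$ in $V\setminus E$, and Lemma \ref{caplem} gives $\mu(E)=0$. Thus $-\I v\leq\mu\leq C_0$ in all of $V$. Letting $M\to\infty$, we find that $-\I\psi\leq C_0$ in $V$.

The same argument applies to $-u$ and the nonlinearity $-\Phi(e,-p)$. Therefore $\I u$ is a bounded function in $V$ that vanishes off $E$. Finally, $E$ has zero Lebesgue measure, by Lemma \ref{caplem} applied to $\one_E\,dx$. So $\I u=0$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}(i)]
Write $\mu_*=-\I u$. By Lemma \ref{comparison}, $u\geq0$. Apply Proposition \ref{key} to $\psi=(u-\delta)_+$, where $\delta>0$. On $\{v>u\}$ we have $v>\psi$, and so $-\I v\leq0$ there. Lemma \ref{comparison} then gives $u-\delta\leq v\leq u$.

The measure $\mu$ lives on $\{v=u-\delta\}\cup\{v=0\}$. Using Lemma \ref{contact} first with the function $u-\delta$, and then with the function $0$, we obtain $\mu\leq\mu_*$.

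Now let $\delta\to0$, choosing $M=M(\delta)\to0$ so that $M\|\nabla\psi\|_2^2\to0$. Then $\mu\to\mu_*$ weakly, and \eqref{keyest} yields $\W_R(\mu_*)\leq C\mu_*(\R^d)$. Let $R\to\infty$. The capacity bound follows from Lemma \ref{caplem}.
\end{proof}

\part*{Part I: Removing one layer at a time}

\section{The scheme}

We first outline the argument, ignoring $M$ and all questions of regularity. Let $v_t$ solve the obstacle problem with obstacle $\psi-t$, and let $\mu_t=-\I v_t$. Translation invariance keeps the gradient $w=\nabla v_t$ bounded. The measures $\mu_t$ decrease to zero. The layer $\omega_t=-\partial_t\mu_t$ is the equilibrium measure of $\supp(\mu_t)$ for the linearized operator $\L$, so a decaying function that is $\L$-subharmonic off this support has non-negative integral against $\omega_t$.

Off the support, $\L w=0$, and so
$$\L|w|^2(x)\approx\int\frac{|w(x+z)-w(x)|^2}{|z|^{d+\alpha}}\,dz.$$
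Because $\L$ is nonlocal, this quantity sees the oscillation of $w$ at every place and scale. We construct a square function $S\geq cW_{\mu_t}$ for which $A|w|^2-S$ is subharmonic off the support, $A$ being a large constant. It follows that $\int W_{\mu_t}d\omega_t\leq C\omega_t(\R^d)$. By \eqref{incr}, the left hand side controls $-\partial_t\W(\mu_t)$, and it remains to integrate in $t$.

To make this rigorous, we replace $\I$ by a bounded operator and the derivative in $t$ by a difference. Throughout Part I we write $\Phi$ for $\Phi_L$, and fix $0<\lambda\leq\Lambda$ such that $\lambda\leq\Phi'\leq\Lambda$ and $\Phi'$ is $\Lambda$-Lipschitz in $p$. Constants denoted by $C$ are independent of the parameter $\eps$ introduced next.

\section{Step I: The regularized obstacle problem}

For $\eps>0$ set
$$\gamma(\rho)=\rho^{-\alpha}\min(1,\rho/\eps)^{2\alpha},\qquad k(z)=k(|z|)=|z|^{-d}\gamma(|z|).$$
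Then $k\leq|z|^{-d-\alpha}$, with equality for $|z|\geq\eps$, and $\int k(z)(1+|z|^{-1})\,dz<\infty$. Moreover
\begin{equation}\label{gam}
\Bigl(\frac\rho R\Bigr)^\alpha\leq\frac{\gamma(\rho)}{\gamma(R)}\leq\Bigl(\frac R\rho\Bigr)^\alpha\quad(\rho\leq R),\qquad k(r)\approx\int_r^\infty k(\rho)\frac{d\rho}\rho,
\end{equation}
the last comparison because $\alpha<d$. With $F_z=\Phi(\hat z,D_zv)$, define
\begin{equation}\label{Ieps}
\I_\eps v(y)=\int F_z(y)|z|k(z)\,dz=\frac12\int\bigl[F_z(y)-F_z(y-z)\bigr]|z|k(z)\,dz.
\end{equation}
The two expressions agree since $F_{-z}(y)=-F_z(y-z)$.

By a \emph{jump operator} we mean an operator
$$\L F(x)=\int c(x,z)\,\delta_zF(x)\,k(z)\,dz,\qquad\lambda\leq c(x,z)=c(x+z,-z)\leq\Lambda.$$
Such an operator is symmetric and bounded on $L^1$ and $L^\infty$, and $\int\L F=0$ for $F\in L^1$. For bounded $v,v'$ we have $\I_\eps v-\I_\eps v'=\L(v-v')$, where $c$ is the mean of $\Phi'(\hat z,\cdot)$ between $D_zv'$ and $D_zv$.

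\begin{lem}\label{obst}
For each $t\geq0$ there is an $L$-Lipschitz function $v_t\geq\psi-t$ such that the continuous function
$$\mu_t=-\I_\eps v_t+M(v_t-\psi)$$
is non-negative and vanishes on $\{v_t>\psi-t\}$. Furthermore:
\begin{enumerate}
\item $|v_t|\leq\|\psi\|_\infty$, so that $\mu_t=0$ for $t>2\|\psi\|_\infty$;
\item $\|v_t\|_1+\|\nabla v_t\|_1$ is bounded uniformly in $t$;
\item for $h>0$ we have $0\leq v_t-v_{t+h}\leq h$ and $\mu_{t+h}\leq\mu_t$, and $\mu_{t+h}$ vanishes on $\{v_t-v_{t+h}<h\}$;
\item $v_0\leq\psi+CM^{-1/\alpha}$ and $\mu_0\leq(-\I_\eps\psi)_+$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\tau>0$ with $\tau(M+\Lambda\int k)<1$. For any jump operator, $1-\tau M+\tau\L$ preserves positivity and has norm at most $1-\tau M$ on $L^1$ and $L^\infty$. Hence
$$T_tv=\max\bigl(\psi-t,\ v+\tau[\I_\eps v-M(v-\psi)]\bigr)$$
is an order-preserving contraction of the space of bounded continuous functions. Its fixed point $v_t$ has the stated properties of $\mu_t$ and $v_t\geq\psi-t$.

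Iterate $T_t$ starting from $0$. As $\I_\eps$ commutes with translations and is unaffected by adding constants, the iteration preserves the inequalities $v(\cdot+y)\leq v+L|y|$ and $|v|\leq\|\psi\|_\infty$. Likewise, the iterates of $T_t$ and $T_{t+h}$ differ by a quantity in $[0,h]$. Item (2) follows from
\begin{align*}
\|T_tv\|_1&\leq(1-\tau M)\|v\|_1+2\|\psi\|_1,\\
\|\delta_yT_tv\|_1&\leq(1-\tau M)\|\delta_yv\|_1+2\|\delta_y\psi\|_1 .
\end{align*}

Put $g=v_t-v_{t+h}$. Then $\mu_t-\mu_{t+h}=(M-\L')g$ for a jump operator $\L'$. If $\mu_{t+h}(x)>0$, then $v_{t+h}(x)=\psi(x)-t-h$, which forces $g(x)=h$. So $x$ is a maximum point of $g$, and $\mu_t(x)>\mu_{t+h}(x)$. This proves (3).

Similarly, at a point where $\mu_0>0$ the function $v_0-\psi$ attains its minimum value zero, so $\mu_0\leq-\I_\eps\psi$ there. Finally, let $\rho=M^{-1/\alpha}$. The second formula in \eqref{Ieps} gives $|\I_\eps(\psi*\chi_\rho)|\leq C\rho^{1-\alpha}=CM\rho$. Thus $\bar v=\psi*\chi_\rho+C'\rho$ satisfies $T_0\bar v\leq\bar v$ if $C'$ is large, and so $v_0\leq\bar v$.
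\end{proof}

\section{Step II: A square function}

In this section $v$ is any bounded $L$-Lipschitz function with $w=\nabla v\in L^2$. Set
$$\beta(y,\rho)=\inf_{\ell\text{ affine}}\ \frac1\rho\fint_{B(y,\rho)}|v-\ell|.$$
Dorronsoro's theorem \cite{Dor} states that
\begin{equation}\label{dor}
\int_0^\infty\!\!\int_{\R^d}\beta(y,\rho)^2\,dy\,\frac{d\rho}\rho\leq C\|w\|_2^2 .
\end{equation}
Apply it to a Sobolev extension of $y\mapsto v(y)-a\cdot y$ from the ball $B(x,2R)$. We find that, for any $a\in\R^d$,
\begin{equation}\label{locdor}
\int_0^R\!\!\int_{B(x,R)}\beta(y,\rho)^2\,dy\,\frac{d\rho}\rho\leq C\int_{B(x,2R)}|w-a|^2 .
\end{equation}

Let $\eta=\min(2-\alpha,\alpha-1)$. Fix a smooth $\varphi$ with $\one_{B(0,1)}\leq\varphi\leq\one_{B(0,2)}$, put $\varphi_R=R^{-d}\varphi(\cdot/R)$, and define
$$q_R(y)=\int_0^R\Bigl(\frac\rho R\Bigr)^\eta\beta(y,\rho)^2\frac{d\rho}\rho,\qquad S_R=\varphi_R*q_R,\qquad S=\int_0^\infty S_R\frac{dR}R.$$
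By \eqref{dor},
\begin{equation}\label{SL1}
\|S\|_1\leq C_1\|w\|_2^2 .
\end{equation}

\subsection{The square function dominates the Wolff potential}

\begin{lem}\label{major}
Let $\Theta(x,r)=r^{-s}\bigl|\int\I_\eps v(y)\,\varphi(\frac{y-x}r)\,dy\bigr|$. For every $x$,
$$\int_0^\infty\Theta(x,r)^2\frac{dr}r\leq CS(x).$$
\end{lem}

\begin{proof}
The function $\dot v_\rho=\rho\,\partial_\rho(v*\chi_\rho)$ is the convolution of $v$ with a kernel that annihilates affine functions. Hence $|\nabla^j\dot v_\rho|\leq C\rho^{1-j}\beta(y,3\rho)$ on $B(y,2\rho)$ for $j=0,1,2$. Since $\delta_z\delta_{z'}v=-\int_0^\infty\delta_z\delta_{z'}\dot v_\rho\,\frac{d\rho}\rho$, it follows that
\begin{equation}\label{second}
|\delta_z\delta_{z'}v(y)|\leq C\int_0^\infty\rho\min\Bigl(1,\frac{|z|}\rho\Bigr)\min\Bigl(1,\frac{|z'|}\rho\Bigr)\sum_{\xi}\beta(y+\xi,\rho)\frac{d\rho}\rho,
\end{equation}
where $\xi$ runs over $0,z,z',z+z'$.

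Fix $x$, and write
$$\bar\beta(R,\rho)=\fint_{B(x,R)}\beta(y,\rho)\,dy,\qquad J(R)=\int_0^\infty\min\Bigl(\frac\rho R,\frac R\rho\Bigr)^\eta\bar\beta(R,\rho)\frac{d\rho}\rho .$$
We insert the second formula of \eqref{Ieps} into $\Theta$, and split according to the size of $z$.

For $|z|\leq r$, move the difference onto the cut-off. This pairs $F_z$ with a function of mean zero, of size at most $C|z|/r$, supported in $B=B(x,3r)$. Also $|F_z(y)-F_z(y')|\leq\Lambda|\delta_z\delta_{y'-y}v(y)|/|z|$. By \eqref{second}, these $z$ contribute at most
\begin{align*}
Cr^{\alpha-2}&\int_{|z|\leq r}\fint_B\fint_B|\delta_z\delta_{y'-y}v(y)|\,dy\,dy'\frac{dz}{|z|^{d+\alpha-1}}\\
&\leq C\int_0^\infty\Bigl[\int_0^r\Bigl(\frac tr\Bigr)^{2-\alpha}\min\Bigl(1,\frac\rho t\Bigr)\frac{dt}t\Bigr]\min\Bigl(1,\frac r\rho\Bigr)\bar\beta(4r,\rho)\frac{d\rho}\rho .
\end{align*}
The bracket is at most $C\min(1,\rho/r)^{2-\alpha}$, so the contribution is at most $CJ(4r)$.

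For $R<|z|\leq2R$, where $R=2^ir$ and $i\geq0$, we use $|F_z(y)-F_z(y-z)|\leq\Lambda|\delta_z\delta_{-z}v(y)|/|z|$. By \eqref{second}, these $z$ contribute at most
$$C2^{-i(\alpha-1)}\int_0^\infty\min\Bigl(\frac\rho R,\frac R\rho\Bigr)\bigl[\bar\beta(4r,\rho)+\bar\beta(4R,\rho)\bigr]\frac{d\rho}\rho .$$
The terms involving $\bar\beta(4r,\rho)$ sum to at most $CJ(4r)$. Altogether,
$$\Theta(x,r)\leq C\sum_{i\geq0}2^{-i\eta}J(2^{i+2}r),\quad\text{so}\quad\int_0^\infty\Theta^2\frac{dr}r\leq C\int_0^\infty J^2\frac{dR}R.$$

If $y,y'\in B(x,\rho)$ and $3\rho\leq\rho'\leq4\rho$, then $\beta(y,\rho)\leq C\beta(y',\rho')$. Consequently $\bar\beta(R,\rho)^2\leq CS_{4\rho}(x)$ for $\rho>R$. By the Cauchy--Schwarz inequality,
$$J(R)^2\leq CS_R(x)+C\int_R^\infty\Bigl(\frac R\rho\Bigr)^\eta S_{4\rho}(x)\frac{d\rho}\rho .$$
Integration in $R$ finishes the proof.
\end{proof}

\subsection{The linearized operator applied to $S$}

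Let $\L$ be the jump operator with coefficient $c(x,z)=\Phi'(\hat z,D_zv(x))$, and put
$$\Gamma(x)=\int c(x,z)|\delta_zw(x)|^2k(z)\,dz.$$
The chain rule gives, almost everywhere,
\begin{equation}\label{chain}
\nabla\I_\eps v=\L w,\qquad\L|w|^2=\Gamma+2w\cdot\L w .
\end{equation}

\begin{lem}\label{subh}
We have $\L S\leq C_2\Gamma$ almost everywhere, with $C_2$ independent of $\eps$.
\end{lem}

\begin{proof}
By \eqref{SL1} and Fubini's theorem, $\L S(x)=\int_0^\infty\L S_R(x)\frac{dR}R$ for almost every $x$. Fix such an $x$ at which $w(x)$ is defined, and put
$$m(\rho)^2=\fint_{B(x,\rho)}|w-w(x)|^2,\qquad n(\rho)=m(\rho)\gamma(\rho)^{1/2}.$$
Then $m\leq2L$, and \eqref{gam} gives
\begin{equation}\label{nn}
\int_0^\infty n(\rho)^2\frac{d\rho}\rho\leq C\Gamma(x).
\end{equation}
By \eqref{locdor}, $R|\nabla S_R|+R^2|\nabla^2S_R|\leq Cm(6R)^2$ on $B(x,R)$. Use Taylor's formula for the jumps $|z|\leq R$, and discard the term $-S_R(x)$ for the others. This gives
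\begin{equation}\label{three}
\begin{split}
\L S_R(x)\leq{}&C\int q_R(y)\,k\bigl(\max(R,|x-y|)\bigr)dy\\
&+Cm(6R)^2\gamma(R)+Cm(6R)^2\frac{|b_R|}R,
\end{split}
\end{equation}
where $b_R=\int_{|z|\leq R}z\,c(x,z)k(z)\,dz$. Here we used $\int_{|z|\leq R}|z|^2k\leq CR^2\gamma(R)$, which holds because $\alpha<2$. We integrate each term against $dR/R$.

By \eqref{gam} and \eqref{locdor}, the first term contributes at most
$$C\int_0^\infty k(\rho)\Bigl[\int_0^\rho\!\int_{B(x,\rho)}q_R(y)\,dy\frac{dR}R\Bigr]\frac{d\rho}\rho\leq C\int_0^\infty\gamma(\rho)m(2\rho)^2\frac{d\rho}\rho .$$
This, and the contribution of the second term, are at most $C\Gamma(x)$ by \eqref{nn}.

The third term is the one produced by the nonlinearity. The frozen coefficient $\Phi'(\hat z,w(x)\cdot\hat z)$ is even in $z$, so it contributes nothing to $b_R$. For almost every $z$ it differs from $c(x,z)$ by at most $\Lambda\int_0^1|w(x+\tau z)-w(x)|\,d\tau$. Using \eqref{gam} twice, we obtain
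$$|b_R|\leq C\int_0^1\!\!\int_0^{2R}\rho\,\gamma(\rho)m(\tau\rho)\frac{d\rho}\rho\,d\tau\leq CR\gamma(R)^{1/2}\tilde n(R),$$
where
$$\tilde n(R)=\int_0^1\!\!\int_0^{2R}\tau^{-\alpha/2}\Bigl(\frac\rho R\Bigr)^{1-\alpha/2}n(\tau\rho)\frac{d\rho}\rho\,d\tau .$$
As $\alpha<2$, Minkowski's inequality bounds the norm of $\tilde n$ in $L^2(dR/R)$ by a constant times that of $n$. The third term in \eqref{three} is at most $CL\,n(6R)\tilde n(R)$, so its integral is also at most $C\Gamma(x)$.
\end{proof}

\section{Step III: The proof of Proposition \ref{key}}

Fix $\eps$ and $R$. The constants implicit in $O(\cdot)$ below may depend on $\eps,R,M,\psi$, but not on $t$ or $h$.

\subsection{A single layer}
Let $t\geq0$ and $h>0$. Apply the previous section to $v=v_{t+h}$, and set
$$g=v_t-v,\qquad\omega=\mu_t-\mu_{t+h}=(M-\L')g.$$
By Lemma \ref{obst}, $0\leq g\leq h$, $g\in L^1$, $\omega\geq0$, and $\|\omega\|_\infty=O(h)$. The coefficients of $\L'$ and $\L$ differ by at most $\Lambda h/|z|$, so the norm of $\L'-\L$ on $L^1$ is $O(h)$.

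Let $A=\max(C_1,C_2)$ and $F=A|w|^2-S$. Then $\|F\|_1=O(1)$. Since $\L'$ is symmetric and $\int\L'F=0$,
\begin{equation}\label{parts}
\int F\omega=\int\bigl[(h-g)\L F+MgF\bigr]+O(h^2).
\end{equation}
On the open set $\{g<h\}$ we have $\mu_{t+h}=0$, that is, $\I_\eps v=M(v-\psi)$. By \eqref{chain}, almost everywhere on this set,
$$\L|w|^2=\Gamma+2Mw\cdot(w-\nabla\psi)\geq\Gamma+M|w|^2-M|\nabla\psi|^2.$$
By Lemma \ref{subh}, the integrand on the right of \eqref{parts} is therefore at least $Mh(A|w|^2-S-A|\nabla\psi|^2)$ almost everywhere in $\R^d$. Using \eqref{SL1} and $|w|\leq L$, we conclude that
\begin{equation}\label{layer}
\int S\,\omega\leq AL^2\int\omega+AMh\|\nabla\psi\|_2^2+O(h^2).
\end{equation}

Next, $\mu_t=-\I_\eps v+M(v-\psi)+\omega$ is non-negative, so
$$\frac{\mu_t(B(x,r))}{r^s}\leq\Theta(x,r)+C\bigl(M\|\psi\|_\infty+\|\omega\|_\infty\bigr)r^{d-s}.$$
By Lemma \ref{major},
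$$W_{\mu_t}^{2R}\leq CS+CM^2\|\psi\|_\infty^2R^{2(d-s)}+O(h^2).$$
Combining this with \eqref{incr} and \eqref{layer} gives
\begin{align*}
\W_R(\mu_t)-\W_R(\mu_{t+h})\leq{}& C\bigl(1+M^2\|\psi\|_\infty^2R^{2(d-s)}\bigr)\int(\mu_t-\mu_{t+h})\\
&+CMh\|\nabla\psi\|_2^2+O(h^2).
\end{align*}
Sum over $t=0,h,2h,\dots$ with $t\leq2\|\psi\|_\infty$, and let $h\to0$. This proves \eqref{keyest} for $\mu_0$, with a constant independent of $\eps$.

\subsection{Removing the regularization}
Along a sequence $\eps\to0$, the functions $v_0$ converge locally uniformly to an $L$-Lipschitz function $v$ with $0\leq v-\psi\leq CM^{-1/\alpha}$. Dominated convergence in the weak form shows that $\mu_0$ converges to $\mu=-\I v+M(v-\psi)$ as a distribution. Thus $\mu$ is non-negative, and it vanishes on $\{v>\psi\}$.

Outside a fixed large ball, $\mu_0\leq(-\I_\eps\psi)_+\leq C(\psi)|x|^{-d-\alpha}$. Hence $\mu$ is finite and the total masses converge. Lower semicontinuity now gives \eqref{keyest}. Lastly, $M\int(v_0-\psi)=\int\mu_0$, so $v$ is integrable. Being Lipschitz, it tends to zero at infinity. \qed

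\part*{Part II: The construction of a Lipschitz solution}

\section{Solutions with small gradient}

We now prove Theorem \ref{quant}(ii), which contains the `only if' direction of Theorem \ref{main}. We shall switch the source off wherever the gradient of the solution becomes large, and then show that at least half of the mass survives.

Let $\mu$ have a smooth compactly supported density. Let $\ell\in(0,L]$ be small, depending only on $d,\alpha,\Phi,L$; constants $C$ in Part II do not depend on $\ell$. Put $\kap=(\alpha-1)/3=(d-s)/3$. We write $H$ for the space $\dot H^{\alpha/2}(\R^d)\subset L^{2d/(d-\alpha)}$.

\subsection{Littlewood--Paley notation}
Take a radial Schwartz function $P$ with $\widehat P=1$ on $B(0,1)$ and $\widehat P=0$ off $B(0,2)$, and set $P_j=2^{-jd}P(2^{-j}\cdot)$ for $j\in\mathbb Z$. For $u\in H$ and $q\in\{3,\infty\}$, write
$$w=\nabla u,\qquad a_j=P_j*w,\qquad w_j=a_{j-1}-a_j,$$
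$$[u]_q=\bigl\|(2^{-j\kap}\|w_j\|_q)_j\bigr\|_{\ell^q},\qquad\Omega_q(r)=\sup_{|y|\leq r}\|\delta_yw\|_q .$$
Since $w=\sum w_j$ and $\|\delta_yw_j\|_q\leq C\min(1,2^{-j}|y|)\|w_j\|_q$, we have
\begin{equation}\label{besov}
\bigl\|(2^{-j\kap}\Omega_q(2^j))_j\bigr\|_{\ell^q}\leq C[u]_q .
\end{equation}
If $[u]_\infty<\infty$, then $w$ is $\kap$-H\"older continuous, and both $u$ and $w$ tend to zero at infinity. Their supremum norms are controlled by $\|u\|_H$ and $[u]_\infty$.

Set
$$\langle y\rangle_j=1+2^{-j}|y|,\qquad\pi_j=2^{-jd}\langle\cdot\rangle_j^{-d-1},\qquad\theta_j=2^{3\kap j}\pi_j*\mu,$$
and let $\tau_q=\|(2^{-j\kap}\|\theta_j\|_q)_j\|_{\ell^q}$. Then $\tau_\infty<\infty$. Moreover $\|\theta_j\|_3\leq C2^{-js}\|\mu(B(\cdot,2^j))\|_3$, so
\begin{equation}\label{tau}
\tau_3^3\leq C\,\W(\mu).
\end{equation}

For $|a|\leq1$, let $\L_a$ be the operator \eqref{op} with $\Phi(e,p)$ replaced by $\Phi'(e,a\cdot e)p$. The symbol of $-\L_a$ is
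$$m_a(\xi)=c_\alpha\int_{\mathbb S^{d-1}}|\xi\cdot e|^\alpha\,\Phi'(e,a\cdot e)\,de.$$
It is positive, even and homogeneous of degree $\alpha$ in $\xi$. It is smooth in $(a,\xi)$ for $\xi\neq0$, as one sees by rotating the variable $e$. Define $K_{j,a}$ by $\widehat K_{j,a}=i\xi(\widehat P_{j-1}-\widehat P_j)/m_a$. This kernel is odd, $w_j=K_{j,a}*(-\L_au)$, and by scaling
\begin{equation}\label{Kest}
|K_{j,a}(y)|+|\nabla_aK_{j,a}(y)|+2^j|\nabla_yK_{j,a}(y)|\leq C2^{-js}\langle y\rangle_j^{-3d-5}.
\end{equation}

\subsection{The cut-off equation}

\begin{lem}\label{exist}
There exist $\nu\leq\mu$ and an $\ell$-Lipschitz function $u\in H\cap C^1$ such that $-\I u=\nu$, $\nu=\mu$ on $\{|w|\leq\ell/4\}$, and
$$\|u\|_H\leq C\|\mu\|_{H^*},\qquad[u]_3^3\leq C\,\W(\mu),\qquad[u]_\infty<\infty.$$
\end{lem}

\begin{proof}
Let $\widetilde\I$ be the operator associated with $\Phi_\ell$, and let $N=\widetilde\I-\L_0$. Then $N$ has the form \eqref{op}, with a nonlinearity $\Psi(e,p)$ that is $C\ell$-Lipschitz in $p$.

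Fix a density $0\leq\nu\leq\mu$. Define $u\mapsto u'$ on $H$ by $-\L_0u'=\nu+Nu$. By the Cauchy--Schwarz inequality this map has Lipschitz constant $C\ell$, so it is a contraction. Its fixed point $u_\nu$ solves $-\widetilde\I u_\nu=\nu$, depends continuously on $\nu\in H^*$, and satisfies $\|u_\nu\|_H\leq C\|\nu\|_{H^*}\leq C\|\mu\|_{H^*}$.

Suppose that $[u]_q<\infty$, and put $G_z=\Psi(\hat z,D_zu)$. Then $\|\delta_yG_z\|_q\leq C\ell\,\Omega_q(|y|)$. Writing $K=K_{j,0}$, we have
$$K*Nu(x)=-\frac12\iint\bigl[G_z(x-y)-G_z(x)\bigr]\bigl[K(y-z)-K(y)\bigr]\frac{dy\,dz}{|z|^{d+\alpha-1}},$$
because the second bracket has mean zero in $y$. Since $\Omega_q$ is increasing and subadditive, \eqref{Kest} gives
\begin{align*}
\|K*Nu\|_q&\leq C\ell\,2^{3\kap j}\int\min(1,2^{-j}|z|)\,\Omega_q(\max(2^j,|z|))\frac{dz}{|z|^{d+3\kap}}\\
&\leq C\ell\sum_{i\geq j}2^{3\kap(j-i)}\Omega_q(2^i).
\end{align*}
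Also $|K*\nu|\leq C\theta_j$. By \eqref{besov}, $[u']_q\leq C\tau_q+C\ell[u]_q$. Iterating from $u=0$ and using Fatou's lemma, we get $[u_\nu]_q\leq C\tau_q$ for $q=3,\infty$.

Choose a continuous $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\ell/4]$ and to $0$ on $[\ell/2,\infty)$. Consider the map $f\mapsto\zeta(|\nabla u_{f\mu}|)$ on the continuous functions $f:\supp(\mu)\to[0,1]$. The uniform $C^{1,\kap}$ bound and the continuity into $H$ show that it is continuous and has precompact range. By Schauder's theorem it has a fixed point $f$. Set $\nu=f\mu$ and $u=u_\nu$.

On $\supp(\nu)$ we have $|w|\leq\ell/2$. So, if $|y|$ is small, the source $\nu(\cdot+y)$ vanishes on the set $\{u(\cdot+y)>u+\ell|y|\}$. Lemma \ref{comparison} shows that this set is empty. Hence $u$ is $\ell$-Lipschitz, and $\widetilde\I u=\I u$.
\end{proof}

\section{The gradient is small on most of the measure}

\begin{lem}\label{small}
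The function $u$ of Lemma \ref{exist} satisfies
$$\int|w|^2d\mu\leq C\,\W(\mu)+C\sqrt{\W(\mu)\mu(\R^d)}.$$
\end{lem}

\begin{proof}
As $\ell$ is small, $|a_j|\leq1$. Write $\Omega=\Omega_3$, and set
$$o_j=2^{-j\kap}\Omega(2^j),\qquad t_j=2^{-j\kap}\|\theta_j\|_3,\qquad\sigma_j=\pi_j*\bigl(2^j|\nabla a_j|+|w_j|\bigr).$$
By \eqref{besov} and \eqref{tau}, $\sum(o_j^3+t_j^3)\leq C\,\W(\mu)$. Also $\|\sigma_j\|_3\leq C\Omega(2^j)$, since $\nabla P_j$ and $P_{j-1}-P_j$ have mean zero.

Each of the functions $G=\sigma_j$ and $G=\theta_i$, $i\geq j$, satisfies $G(y)\leq\langle x-y\rangle_j^{d+1}G(x)$. If $G_1,G_2$ are two such functions, then averaging over balls of radius $2^j$ gives
\begin{equation}\label{holder}
\int G_1G_2\,d\mu\leq C2^{-3\kap j}\int G_1G_2\theta_j\,dx\leq C2^{-2\kap j}\|G_1\|_3\|G_2\|_3\,t_j .
\end{equation}
Both $\nabla a_j$ and $w_j$ are reproduced by convolution with $P_{j-2}$. Therefore
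\begin{equation}\label{aj}
|w_j(x)|\leq C\sigma_j(x),\qquad|a_j(x)-a_j(y)|\leq C\langle x-y\rangle_j^{d+2}\sigma_j(y).
\end{equation}

Uniformly, $a_j\to w$ as $j\to-\infty$ and $a_j\to0$ as $j\to\infty$. Hence
$$\int|w|^2d\mu=\sum_j\int\bigl(2a_j\cdot w_j+|w_j|^2\bigr)d\mu .$$
By \eqref{holder}, $\sum\int|w_j|^2d\mu\leq C\sum o_j^2t_j\leq C\,\W(\mu)$. For the remaining sum we freeze the slope at $a=a_j(x)$, and write
$$w_j(x)=K_{j,a}*\nu(x)+\mathcal E_j(x),\qquad\mathcal E_j(x)=K_{j,a}*(\I u-\L_au)(x).$$

\emph{The linearization error.} In the weak form of $\I u-\L_au$, terms independent of the space variable contribute nothing. The integrand may thus be replaced by the Taylor remainder of $\Phi(\hat z,\cdot)$ at $a\cdot\hat z$, which is at most $C|D_zu(y)-a\cdot\hat z|^2$. This bound is invariant under $(y,z)\mapsto(y+z,-z)$. By \eqref{Kest},
$$|\mathcal E_j(x)|\leq C\iint\min(1,2^{-j}|z|)\frac{|D_zu(y)-a_j(x)\cdot\hat z|^2}{2^{js}\langle x-y\rangle_j^{3d+5}}\frac{dy\,dz}{|z|^{d+3\kap}}.$$
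Use \eqref{aj} to replace $a_j(x)$ by $a_j(y)$, and integrate against $d\mu(x)$. The inner integral becomes at most
$$C\int\bigl(|D_zu-a_j\cdot\hat z|+\sigma_j\bigr)^2\theta_j\,dy\leq C\,\Omega(\max(2^j,|z|))^2\|\theta_j\|_3 .$$
Consequently
$$\sum_j\int|\mathcal E_j|\,d\mu\leq C\sum_jt_j\sum_{i\geq j}2^{\kap(j-i)}o_i^2\leq C\,\W(\mu).$$

\emph{The main term.} Let $k_j(a,y)=a\cdot K_{j,a}(y)$, which is odd in $y$, and put
$$Z_j(y)=\int k_j(a_j(x),x-y)\,d\mu(x),\qquad Y_j=\sum_{i>j}Z_i,\qquad Z=\sum_jZ_j .$$
By \eqref{Kest}, $|Z_j|+2^j|\nabla Z_j|\leq C\theta_j$. The series converge uniformly because $\mu$ has a bounded integrable density. The main term equals $2\int Z\,d\nu$, which is at most $2\int|Z|\,d\mu$.

Let $B(p)=\sqrt{1+p^2}-1$, so that $|B'|,|B''|\leq1$. Telescoping gives
$$\int B(Z)\,d\mu\leq\sum_j\int\bigl(B'(Y_j)Z_j+Z_j^2\bigr)d\mu,$$
and $\int Z_j^2d\mu\leq Ct_j^3$ by \eqref{holder}. As $k_j$ is odd, $2\int B'(Y_j)Z_j\,d\mu$ equals
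$$\iint\bigl[B'(Y_j(y))k_j(a_j(x),x-y)-B'(Y_j(x))k_j(a_j(y),x-y)\bigr]d\mu(x)\,d\mu(y).$$
We have
$$|Y_j(x)-Y_j(y)|\leq C\langle x-y\rangle_j^{d+2}\sum_{i>j}2^{j-i}\theta_i(y).$$
By \eqref{Kest}, \eqref{aj} and \eqref{holder}, the double integral is therefore at most
$$C\int\Bigl(\sigma_j+\sum_{i>j}2^{j-i}\theta_i\Bigr)\theta_j\,d\mu\leq Ct_j^2\Bigl(o_j+\sum_{i>j}2^{(1-\kap)(j-i)}t_i\Bigr).$$
Summing in $j$ gives $\int B(Z)\,d\mu\leq C\,\W(\mu)$. Since $|p|\leq B(p)+\sqrt{2B(p)}$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}(ii)]
Assume that $\capa_s(E)>0$, and let $\delta\in(0,1)$. A small multiple $\mu_*$ of a nearly extremal measure for $\capa_s(E)$ satisfies
$$\W(\mu_*)\leq\delta^2\mu_*(E),\qquad\mu_*(E)\geq c\,\delta\capa_s(E).$$
Its Wolff potential is bounded, so $\mu_*(B(x,r))\leq Cr^s$. It follows that $\iint|x-y|^{1-s}d\mu_*d\mu_*<\infty$, that is, $\mu_*\in H^*$.

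Apply Lemmas \ref{exist} and \ref{small} to $\mu=\mu_**\chi_\rho$. If $\delta$ is fixed small enough in terms of $\ell$, then
$$(\mu-\nu)(\R^d)\leq\frac{16}{\ell^2}\int|w|^2d\mu\leq\frac{C\delta}{\ell^2}\mu_*(E)\leq\frac12\mu_*(E).$$
As $\rho\to0$, the solutions $u$ remain $\ell$-Lipschitz and bounded in $L^{2d/(d-\alpha)}$. Along a subsequence they converge locally uniformly to an $\ell$-Lipschitz function $u_*$ in the same Lebesgue space, which must tend to zero at infinity. The measure $-\I u_*$ is the weak limit of the measures $\nu$. It is supported on $E$, and has mass at least $\mu_*(E)/2$.
\end{proof}

\appendix
\part*{Appendix}

\section{The singular integral}

We prove Corollary \ref{sio}. The fundamental solution $U$ is the Green function of a symmetric stable process. It is positive, even, smooth off the origin, and homogeneous of degree $1-s$. So $K=\nabla U$ is an odd Calder\'on--Zygmund kernel of dimension $s$. The Wolff condition implies boundedness for every such kernel; see \cite{MPV} and \cite[Appendix A]{JN}.

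Conversely, suppose that the truncations are uniformly bounded. Constants may now depend on that bound. We have $-x\cdot K(x)=(s-1)U(x)\geq c|x|^{1-s}$. As in \cite[Section 3]{JNRT}, pair the truncated transform of $\one_B$ with $(x-x_0)\one_B$, where $B=B(x_0,r)$, and symmetrize. Since $\mu$ has no atoms, this gives $r^{1-s}\mu(B)^2\leq Cr\mu(B)$, that is, $\mu(B)\leq Cr^s$.

We now quote a standard consequence of the weak type estimate of \cite{NTV} and duality \cite[Theorem VII.23]{Chr}, also used in \cite[Appendix C]{JNRT}. Under the growth and boundedness conditions above, for each compact set $F$ there is a function $0\leq h\leq\one_F$ with
$$\int h\,d\mu\geq c\mu(F),\qquad\|K*(h\mu)\|_{L^\infty(\R^d)}\leq C.$$
Theorem \ref{quant}(i), applied to $U*(h\mu)$, gives $\W(h\mu)\leq C\mu(F)$.

Considering the set $\{h\geq c/2\}$ and using inner regularity, we see that every bounded Borel set $F$ has a subset $F'$ with $\mu(F')\geq c'\mu(F)$ and $\W(\mu|_{F'})\leq C\mu(F)$. Apply this to a cube $Q$, then to what remains of $Q$, and so on. By subadditivity,
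$$\W(\mu|_Q)^{1/3}\leq C\sum_{n\geq0}\bigl[(1-c')^n\mu(Q)\bigr]^{1/3}\leq C\mu(Q)^{1/3}.$$
In view of \eqref{incr}, this is the required estimate. \qed

\end{document}
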